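\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\kk}{\mathbf k}
\newcommand{\en}{\mathsf e}
\newcommand{\dd}{\mathbf d}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\les}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

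\title[Equivariant Landau--Lifshitz flow]{Global solutions and bubble towers for the
higher-degree equivariant Landau--Lifshitz flow to $\mathbb S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $m$-equivariant solutions of the damped Landau--Lifshitz equation from $\R^2$
to $\Sp$, which includes the harmonic map heat flow. For every $m\ge2$ we prove that all
finite-energy solutions are globally smooth, with no bound on the energy and no
corotational assumption. The statement is false for $m=1$. We then determine the
asymptotics. Each solution converges to a tower of $N\ge0$ harmonic maps. The angles between
consecutive bubbles lock to values fixed by the ratio of precession to damping, and the
scales obey explicit laws. Every $N$ occurs. The proof rests on a nonlinear correction of the
modulation parameters and a monotonicity formula for the interactions between bubbles.
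\end{abstract}

\maketitle
\tableofcontents

%------------------------------------------------------------
\section{Introduction and Results}

The Landau--Lifshitz equation for a map $\mathbf u(t,\cdot):\R^2\to\Sp\subset\R^3$ is
\begin{equation}\label{LL}
 \mathbf u_t=a\,\tau(\mathbf u)+b\,\mathbf u\times\tau(\mathbf u),\qquad
 \tau(\mathbf u)=\Delta\mathbf u+|\nabla\mathbf u|^2\mathbf u .
\end{equation}
Throughout, $a>0$, $b\in\R$ and $\ga:=a+ib$. When $b=0$ this is the harmonic map heat flow.
The energy $\frac12\int|\nabla\mathbf u|^2dx$ decreases at the rate
$a\|\tau(\mathbf u)\|_{L^2}^2$. It is invariant under dilations, so the problem is critical.

By Struwe's theory \cite{St}, extended to \eqref{LL} in \cite{GH,Ha,LZ}, a solution can lose
regularity only by concentrating harmonic maps. For the heat flow, the concentration is
described along sequences of times in \cite{Q}, and continuously in time in \cite{JL,JLS}.
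It is excluded for energies below $4\pi$ \cite{LZ}, and below $8\pi$ in degree zero
\cite{CH}. Above these levels, energy and topology alone do not decide the question.

We study \emph{$m$-equivariant} maps. Identify $\R^3$ with $\mathbb C\times\R$, put
$\kk=(0,0,1)$, and write, in polar coordinates,
\[
 \mathbf u=(e^{im\theta}V(t,s),\,v_3(t,s)),\qquad s=\log r,\qquad V=v_1+iv_2 .
\]
We call $v=(V,v_3)$ the \emph{profile}, and set $v^h=(V,0)$. The energy equals $2\pi E(v)$,
where
\[
 E(v)=\int_\R\en(v)\,ds,\qquad \en(v)=\tfrac12\big(|v_s|^2+m^2|v^h|^2\big),
\]
and \eqref{LL} becomes
\begin{equation}\label{eq}
 v_t=e^{-2s}(a\,\cT+b\,v\times\cT),\qquad \cT=\cT(v):=v_{ss}-m^2v^h+2\en(v)v .
\end{equation}
A finite-energy profile has limits $v(\pm\infty)\in\{\kk,-\kk\}$. The natural distance
between profiles is that of $H^1=H^1(\R,ds)$, which controls both the energy norm and the
uniform norm. The rotation $v\mapsto(\bar V,-v_3)$ is a symmetry of \eqref{eq}, so we may
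assume $v(+\infty)=\kk$. With
\[
 h(s)=\operatorname{sech}(ms),\qquad \hat h(s)=\tanh(ms),
\]
the nonconstant equivariant harmonic maps have profiles
$Q=(e^{i\al}h(s-\si),\pm\hat h(s-\si))$. Such a map has scale $\la=e^\si$, phase $\al$, and
energy $E(Q)=2m$.

A profile is \emph{corotational} if $V$ is real. This condition is preserved only when
$b=0$, and it then reduces \eqref{eq} to a scalar equation. For $m=1$, singularities do form
in finite time, both for the corotational heat flow \cite{CDY,RS} and for \eqref{LL}
\cite{XZ}. For $m\ge3$, Gustafson, Nakanishi and Tsai \cite{GNT} proved that solutions of
\eqref{LL} of degree $m$ and nearly minimal energy are global and converge to a harmonic
map. For $m=2$ they treated only the corotational heat flow, because they could not control
the phase. Gustafson and Roxanas \cite{GR} went beyond the perturbative regime. They
obtained global existence and convergence for the corotational heat flow when $m\ge4$, the
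polar angle runs from $\pi$ to $0$, and $E(v_0)\le3E(Q)$. They pointed to the equivariant
class and to \eqref{LL} as the next step. The corotational problem has since been solved
completely (see also \cite{Sa} for the disc):

\begin{theorem}[Kim--Merle \cite{KM} for $m\ge3$, Jeong--Kim \cite{JK} for $m=2$]\label{known}
Let $b=0$ and $m\ge2$. Every finite-energy corotational solution is global and converges to
a sum of harmonic maps of one sign. For $m\ge3$ the largest scale converges and the others
decay at universal polynomial rates. For $m=2$ the largest scale is determined by the tail
of the data, and the others decay at exponential-type rates.
\end{theorem}

The proofs start from the scalar bubble decomposition of \cite{JL}, and each bubble carries
only a scale and a sign. For equivariant maps the sign is replaced by a phase which moves,
so that two bubbles can pass from repelling to attracting one another. To our knowledge,
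global regularity for large equivariant data was not known for any $m\ge 2$, even when $b=0$.
Our main result settles this in the optimal range of $m$.

\begin{theorem}\label{global}
Let $m\ge2$, $a>0$, $b\in\R$. For every $m$-equivariant initial map of finite energy, the
solution of \eqref{LL} exists for all time and is smooth for $t>0$.
\end{theorem}

To describe the asymptotics, take scales $\la_j=e^{\si_j}$ with $\la_1>\dots>\la_N$, and
phases $\al_j$. Put $\iota_j=(-1)^{j-1}$, $h_j=h(\cdot-\si_j)$,
$\hat h_j=\hat h(\cdot-\si_j)$, and define the \emph{$N$-tower}
\begin{equation}\label{tower}
 U=\kk+\sum_{j=1}^N(Q_j-\iota_j\kk),\qquad Q_j=(e^{i\al_j}h_j,\ \iota_j\hat h_j).
\end{equation}
Finally, let $\kappa=\frac{4m^2}{\pi}\sin\frac\pi m$.

\begin{theorem}\label{asym}
In Theorem \ref{global}, normalize $v_0(+\infty)=\kk$. There is an integer $N\ge0$ with
$v_0(-\infty)=(-1)^N\kk$, and there are $C^1$ parameters $\la_j(t),\al_j(t)$, defined for
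$t\ge t_*$, such that as $t\to\infty$
\[
 E(v(t))\to NE(Q),\qquad \|v(t)-U(t)\|_{H^1}\to0,\qquad \la_j/\la_{j-1}\to0\quad(2\le j\le N).
\]
If $N\ge1$, then moreover:
\begin{enumerate}
\item For $2\le j\le N$, we have $\al_j-\al_{j-1}\to\pi+(-1)^{j-1}\arg\ga$ modulo $2\pi$.
\item If $m\ge3$, then $\al_1$ converges, $\la_1\to c_1\in(0,\infty)$, and
$\la_j(t)=(c_j+o(1))\,t^{-\beta_j}$ for $2\le j\le N$, where
\[
 \beta_j=\frac12\Big(\frac m{m-2}\Big)^{j-1}-\frac12,\qquad
 c_j=\Big(\frac{\beta_j\,c_{j-1}^m}{\kappa|\ga|}\Big)^{\frac1{m-2}} .
\]
\item If $m=2$, then $\la_1=t^{o(1)}$, the quantity
\begin{equation}\label{tail}
 2\log\la_1(t)+i\al_1(t)-\frac2\pi\int_{t_*}^te^{-i\al_1(t')}\,V_0(\tfrac12\log t')\,\frac{dt'}{t'}
\end{equation}
has a finite limit, and for $2\le j\le N$
\[
 \log\frac1{\la_j(t)}=\Big(\frac{16|\ga|}\pi+o(1)\Big)\int_{t_*}^t\frac{dt'}{\la_{j-1}(t')^2}.
\]
\end{enumerate}
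\end{theorem}

The degree fixes only the parity of $N$. Nevertheless, all values occur.

\begin{theorem}\label{exist}
Let $m\ge2$, $a>0$, $b\in\R$, $N\ge1$ and $\delta>0$. There is a smooth equivariant initial
map with $E(v_0)<NE(Q)+\delta$ whose solution converges to an $N$-tower.
\end{theorem}

\noindent\emph{Remarks.}
\begin{itemize}
\item Suppose $v_0(\pm\infty)=\pm\kk$ and $E(v_0)\le3E(Q)$. Then $N=1$: if $N=3$ the solution
would be static, which Proposition \ref{coer} forbids. So for $m\ge3$ it converges to a fixed
harmonic map. By Theorem \ref{exist}, the constant $3$ of \cite{GR} is the exact threshold
for this conclusion in the equivariant class.
\item For $m=2$, \eqref{tail} shows that $\la_1$ and $\al_1$ converge whenever
$\int_0^\infty|V_0|\,ds<\infty$. Without some such condition the scale need not converge
\cite{GNT}.
\item For the corotational heat flow, (1) says that all bubbles have the same sign, and (2)
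and (3) reduce to the laws of \cite{KM} and \cite{JK}. We do not use Theorem \ref{known}
or \cite{JL}.
\item Damping is essential to our proof, and we obtain nothing for Schr\"odinger maps
($a=0$). For that equation, see \cite{BPT} for the case $m=2$ near one harmonic map, and
\cite{Y} for a construction of towers.
\end{itemize}

Here is an outline of the argument. Near a tower, the dissipation controls both the remainder
and the interactions $H_j$ between consecutive bubbles. This idea comes from \cite{KM}, and
is related to Topping's repulsion estimates \cite{To}. It gives
$|\frac d{dt}|H_j||\les\|\tau\|_{L^2}^2$, so a solution close to a tower at one late time
stays close to it.

The parameters $w_j=m\si_j+i\iota_j\al_j$ then formally satisfy
\[
 \dot w_j=m\kappa\ga\,\la_j^{-2}(\bar H_j-H_{j+1}),\qquad H_j=e^{w_j-\bar w_{j-1}} .
\]
As in \cite{GNT}, we use localized orthogonality conditions and must correct $w_j$ to justify
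this. A correction linear in the remainder produces errors that the dissipation does not
directly control when $m\le3$. We use instead a nonlinear correction, defined by an ODE in
the variable $s$, which treats all $m\ge2$ together. Since the interactions have no sign, we
control their time integral by a monotonicity formula. It follows that the largest bubble
cannot shrink as fast as a finite-time singularity requires. The derivation of \eqref{tail}
adapts the exterior arguments of \cite[Section 9]{GNT} and \cite{JK}, and Theorem \ref{exist}
comes from a Lusternik--Schnirelmann argument.

%------------------------------------------------------------
\section{Maps Near a Bubble Tower}

From now on $m\ge2$. Norms and integrals are taken over $(\R,ds)$ unless stated otherwise.
Implicit constants may depend on $m$, $\ga$, $N$ and a bound for the energy.

\subsection{Analytical ingredients}

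Set $\Theta=\|e^{-s}\cT(v)\|_{L^2}$. We call a profile \emph{smooth} if its map is smooth and
$\nabla\mathbf u\in H^n(\R^2)$ for all $n$. In that case $|v-v(-\infty)|+|v_s|=O(e^{ms})$ as
$s\to-\infty$. We take the following standard local theory as known; see \cite{St,GH,Ha,LZ}.

\begin{proposition}\label{lwp}
A finite-energy profile $v_0$ gives rise to a unique maximal solution
$v\in C([0,T);v_0+H^1)$ of \eqref{eq} with $\Theta\in L^2_{loc}([0,T))$. It is smooth for
$t>0$, depends continuously on $v_0$ on compact time intervals, and satisfies
\begin{equation}\label{diss}
 E(v(t))+a\int_0^t\Theta^2dt'=E(v_0).
\end{equation}
If $T<\infty$, then $v(t)$ has no limit in $v_0+H^1$ as $t\to T$.
\end{proposition}

In the equivariant class this is a contraction argument. Let $\varphi$ be a smooth
equivariant map close to $\mathbf u_0$. Stereographic projection from $-\varphi(x)$ turns
\eqref{LL} into a semilinear equation with principal part $\p_t-\ga\Delta$ for a section of
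$\varphi^*T\Sp$. Equivariant sections in $H^1(\R^2)$ are bounded, and one iterates in
$C_tH^1\cap L^2_tH^2$.

We shall use the Bogomolny fields $p^\pm=v_s\pm m(\kk-v_3v)$. If $D_s$ denotes the covariant
derivative along $v$, direct computation gives
\begin{equation}\label{bog}
 \tfrac12|p^\pm|^2=\en\pm m\,\p_sv_3,\qquad |p^+-p^-|=2m|V|,\qquad (D_s\pm mv_3)p^\pm=\cT .
\end{equation}
Thus the energy $E(v;I)$ on an interval $I$ is at least $m\operatorname{osc}_Iv_3$. Near a
pole, $\en$ is comparable to $|v_s|^2+|v-\text{pole}|^2$. For solutions,
\begin{equation}\label{local}
 \p_t\en=\p_s(v_s\cdot v_t)-ae^{-2s}|\cT|^2,\qquad
 \p_t\tfrac12|p^\pm|^2=\p_s(p^\pm\cdot v_t)-ae^{-2s}|\cT|^2 .
\end{equation}

\subsection{Bubbling description}

For $N\ge1$ put $\mu_j=\la_j/\la_{j-1}$ and
\[
 d_N(v)=\inf\Big(\|v-U\|_{H^1}+\sum_{j=2}^N\mu_j\Big),
\]
the infimum being over $N$-towers. Call $v$ \emph{$(N,\delta)$-ordered} if
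$E(v)\le2mN+\delta$ and there are points $s_N<\dots<s_0$ with $|v(s_j)-(-1)^j\kk|\le\delta$.

\begin{lemma}\label{ordered}
For every $\eta>0$ there is $\delta>0$ such that $(N,\delta)$-ordered profiles satisfy
$d_N(v)\le\eta$.
\end{lemma}

\begin{proof}
Take a sequence of such profiles with $\delta\to0$. By \eqref{bog}, each interval
$[s_j,s_{j-1}]$ has energy at least $2m-o(1)$. Hence it has energy $2m+o(1)$, and
$v_s-\iota_jm(\kk-v_3v)\to0$ in $L^2$ on it. Choose $\si_j$ in this interval with
$v(\si_j)=(e^{i\al_j},0)$. By Gronwall's inequality, for each fixed $L$ we have $v-Q_j\to0$
in $H^1$ on the part of the interval where $|s-\si_j|\le L$. Since $V\to0$ at the endpoints,
their distance from $\si_j$ tends to infinity, so $\mu_j\to0$.

The $N$ windows $|s-\si_j|\le L$ contain all the energy except $O(e^{-2mL})+o(1)$. On each
remaining interval $v$ therefore stays near one pole, and is within $O(e^{-mL})+o(1)$ of it
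in $H^1$. The same holds for $U$. Now let $L\to\infty$.
\end{proof}

The next lemma is the equivariant form of the energy identity of \cite{Q}.

\begin{lemma}\label{seq}
Let $v_n$ be smooth profiles with $\Theta(v_n)\to0$, $E(v_n;[0,1])\to0$ and
$E(v_n;(-\infty,0])\to E_*<\infty$. Then $E_*=2mN$ for an integer $N\ge0$, and there are
points $s_N^n<\dots<s_0^n=0$ at which $v_n$ is $o(1)$-close to alternating poles.
\end{lemma}

\begin{proof}
By \eqref{bog}, $|\p_s(|p^+||p^-|)|\le|\cT|(|p^+|+|p^-|)$. Hence
$|p^+||p^-|\les e^s\Theta(v_n)$ for $s\le0$. Fix a small $\delta>0$. Since $V_n(-\infty)=0$
and $V_n(0)\to0$, the components of $\{s<0:|V_n|>\delta\}$ are bounded and do not touch $0$.

On such a component the larger of $|p^\pm|$ is at least $m\delta$. So one of the two, the same
throughout, is $o(1)e^s$. Then $v_3$ is strictly monotone there, and passes from
$\mp\sqrt{1-\delta^2}$ to $\pm\sqrt{1-\delta^2}$. By \eqref{bog} the component has energy
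$2m+O(\delta^2)+o(1)$. In particular, the number of components is bounded.

On each complementary interval, multiply the horizontal part of $\cT$, namely
$V_{ss}-m^2V+2\en V$, by $\bar V$ and integrate. At the endpoints
$|V_s|\le m\delta+\min|p^\pm|=m\delta+o(1)$, and $\int_{-\infty}^0|\cT|=o(1)$. So the interval
has energy $O(\delta^2)+o(1)$. Thus $E_*=2mN+O(\delta^2)$, where $N$ is the number of
components for large $n$. Let $\delta\to0$ slowly with $n$, and take their left endpoints as
the $s_j^n$.
\end{proof}

\subsection{Approximate solution and modulation parameters}

An orthonormal frame of the tangent plane at $Q_j$ is
\[
 f^1_j=(e^{i\al_j}\hat h_j,\,-\iota_jh_j),\qquad f^2_j=Q_j\times f_j^1=(\iota_jie^{i\al_j},0).
\]
For $X\in\R^3$ put $[X]_j=X\cdot f^1_j+iX\cdot f_j^2$, so that $[Q_j\times X]_j=i[X]_j$. Define
\[
 Z_j=[v]_j=[v-Q_j]_j,\qquad w_j=m\si_j+i\iota_j\al_j,\qquad
 H_j=e^{w_j-\bar w_{j-1}}=\mu_j^me^{i\vartheta_j},
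\]
where $\vartheta_j=\iota_j(\al_j-\al_{j-1})$ and $2\le j\le N$. We set $H_1=H_{N+1}=0$ and
$h_0=h_{N+1}=0$. Differentiating the frame gives, for time-dependent $v$ and parameters,
\begin{equation}\label{Zt}
 \p_tZ_j=[v_t]_j-(v\cdot Q_j)h_j\dot w_j-i(\Im\dot w_j)\hat h_jZ_j .
\end{equation}

Fix $0\le\zeta\in C_c^\infty(-1,1)$ with $\int\zeta h=1$. We impose
\begin{equation}\label{orth}
 \int Z_j(s)\,\zeta(s-\si_j)\,ds=0,\qquad 1\le j\le N .
\end{equation}
At $v=Q_j$, the differential of the left side with respect to $w_j$ is $-dw_j$. By the
implicit function theorem, if $d_N(v)$ is small there are parameters satisfying \eqref{orth}
and
\[
 \dd:=\|g\|_{H^1}+\sum_{j=2}^N\mu_j\les d_N(v),\qquad g:=v-U .
\]
They are unique among parameters with small $\dd$, with the phases taken modulo $2\pi$, and
they depend smoothly on $v$. We always use these parameters. Differentiating \eqref{orth}
and using \eqref{Zt} gives
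\begin{equation}\label{crude}
 |\dot w_j|\les\la_j^{-1}\|e^sv_t\|_{L^2}.
\end{equation}

Write
\[
 G=|g|+|g_s|,\qquad \tilde h_j=h_{j-1}+h_{j+1},\qquad \cI=\sum_{i\ne l}h_ih_l,\qquad
 \cD=\sum_{j=2}^N\frac{|H_j|}{\la_j}.
\]
Let $I_j=[\si_{j+1},\si_{j-1}]$, where $I_1$ extends to $+\infty$ and $I_N$ to $-\infty$. On
$I_j$, the difference $U-Q_j$ is the sum over $i\ne j$ of $Q_i$ minus its nearby pole. Hence
\begin{equation}\label{UQ}
 |U-Q_j|+|\p_s(U-Q_j)|\les\tilde h_j\quad\text{on }I_j .
\end{equation}
The formulas for $\cT$ and $\en$ make sense for any $\R^3$-valued function, and $U$ is an
approximate harmonic map:
\begin{equation}\label{approx}
 |\cT(U)|+\big||U|^2-1\big|+\big|\p_s|U|^2\big|\les\cI,\qquad \|e^{-s}\cI\|_{L^2}\les\cD .
\end{equation}
Indeed, $\en(Q_j)=m^2h_j^2$ and $\cT(Q_j)=0$, so
$\cT(U)=2m^2\sum h_j^2(U-Q_j)+O(\cI)=O(\cI)$. For $|U|^2$, expand around the $Q_j$ whose
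centre is nearest to $s$, and note that the vertical part of $Q_i$ differs from its nearby
pole by $O(h_i^2)$. Finally, for $l>i$ we have $h_ih_l\les(\la_l/\la_i)^m\le|H_l|$ on
$[\si_l,\si_i]$, with decay at rate $2m$ outside this interval.

\subsection{Linearized estimates}

We drop the index $j$ when no confusion can arise. Let
\[
 \cL=\p_s^2-m^2(1-2h^2)=(\p_s-m\hat h)(\p_s+m\hat h),\qquad \cL h=0 .
\]
We have $Q_s=-mhf^1$, $f^1_s=mhQ$, $f^2_s=0$ and $\kk=\iota(\hat hQ-hf^1)$. Therefore any
$\R^3$-valued function $\xi$, with normal component $\nu=\xi\cdot Q$, satisfies
\begin{equation}\label{lin}
 [\xi_{ss}-m^2\xi^h+2m^2h^2\xi]=\cL[\xi]+O\big(h(|\nu|+|\nu_s|)\big).
\end{equation}

\begin{lemma}\label{linest}
If $e^{-s}y\in H^1$, then
\[
 \|e^{-s}y\|_{H^1}\les\|e^{-s}\cL y\|_{L^1+L^2}+\la^{-1}\Big|\int y(s)\,\zeta(s-\si)\,ds\Big| .
\]
\end{lemma}

\begin{proof}
Translate so that $\si=0$, and let $q=y_s+m\hat hy$. Then $(hq)_s=h\cL y$ and $hq\in L^1$.
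Integrating from $+\infty$ when $s\ge0$, and from $-\infty$ when $s\le0$, gives
$|q|\les e^{-m|\cdot|}*|\cL y|$. Next, $y=y(0)h+h\int_0^sq/h$, so
$|y-y(0)h|\les e^{-m|\cdot|}*|q|$. Since $m>1$, Young's inequality applies with the weight
$e^{-s}$, and $e^{-s}h\in H^1$. Pairing with $\zeta$ bounds $y(0)$.
\end{proof}

Now take $\xi=v-Q_j$, for which $\nu=-\frac12|\xi|^2$, and put
\[
 \Xi=|\xi|+|\xi_s|,\qquad W=hZ_s-h_sZ .
\]
Subtracting $\cT(Q)=0$ from $\cT(v)$ and using \eqref{lin} and \eqref{UQ}, we find
\begin{equation}\label{LZ}
 [\cT]=\cL Z+O(\Xi^2),\qquad W_s=h\cL Z,\qquad |W|\les h\Xi,\qquad
 \Xi\les G+\tilde h\ \text{ on }I_j .
\end{equation}
The Wronskian $W$ detects the neighbouring bubbles.

\begin{lemma}\label{wron}
Let $K\ge1$, and let $\dd$ be small depending on $K$. Put $S^-=\si_{j+1}+K$ (or $-\infty$ if
$j=N$) and $S^+=\si_{j-1}-K$ (or $+\infty$ if $j=1$). With constants independent of $K$,
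\begin{gather*}
 \int_{S^+-1}^{S^+}|W-8m\bar H_j|\les e^{-mK}|H_j|\quad(j\ge2),\\
 \int_{S^-}^{S^-+1}|W-8mH_{j+1}|\les e^{-mK}|H_{j+1}|\quad(j<N),\\
 \int_{S^-}^{S^+}h\tilde h^2\les e^{-mK}(|H_j|+|H_{j+1}|).
\end{gather*}
\end{lemma}

\begin{proof}
Near $S^+$ we have $h=2e^{-m(s-\si_j)}(1+O(h^2))$ and $h\simeq e^{mK}|H_j|$. Expanding
$Q_{j-1}$ about its pole gives $Z=2e^{m(s-\si_{j-1})}e^{-i\vartheta_j}$, up to an error which,
together with its derivative, is $O(e^{-2mK}+C_K\dd+G)$. This yields the first estimate.
Near $S^-$ the leading terms are $h=2e^{m(s-\si_j)}$ and
$Z=-2e^{-m(s-\si_{j+1})}e^{i\vartheta_{j+1}}$, which yields the second. The third follows
from $h_jh_{j-1}\les|H_j|$, $h_jh_{j+1}\les|H_{j+1}|$ and
$\int_{S^-}^{S^+}\tilde h\les e^{-mK}$.
\end{proof}

\subsection{Coercivity of the dissipation}

\begin{proposition}\label{coer}
If $v$ is a smooth profile and $d_N(v)$ is small enough, then
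\[
 \|e^{-s}G\|_{L^2}+\cD\les\Theta .
\]
\end{proposition}

\begin{proof}
The left side is finite since $v$ is smooth. Let $3L$ be the least distance between the
$\si_j$, so that $L\to\infty$ as $\dd\to0$. Choose a partition of unity $\chi_j$, with
$\chi_j=1$ near $\si_j$, supported in $[\si_{j+1}+L,\si_{j-1}-L]$, and with
$|\chi_j'|+|\chi_j''|\les1/L$. (If $N=1$, take $\chi_1=1$.) On the support of $\chi_j$ we
have $\tilde h_j\les e^{-mL}$.

Let $y=[g]_j$ and $\nu=g\cdot Q_j$. The constraint $|v|=1$ reads
$2\nu=1-|U|^2-2g\cdot(U-Q_j)-|g|^2$. By \eqref{UQ} and \eqref{approx},
\begin{equation}\label{normal}
 |\nu|+|\nu_s|\les\cI+(\tilde h_j+|g|)G,\qquad\text{hence}\qquad G\les|y|+|y_s|+\cI
\end{equation}
on the support of $\chi_j$. In the identity
\[
 \cT(v)-\cT(U)=g_{ss}-m^2g^h+2\en(v)g+2(\en(v)-\en(U))U
\]
we have $|[U]_j|\les\tilde h_j$ and $\en(v)g=m^2h_j^2g+O((\tilde h_j+G)G)$. So \eqref{lin},
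\eqref{approx} and \eqref{normal} give
\[
 |\cL y|\les|\cT(v)|+\cI+(\tilde h_j+G)G .
\]
By \eqref{orth} and \eqref{UQ},
$\la_j^{-1}|\int y\,\zeta(\cdot-\si_j)|\les\la_j^{-1}(|H_j|+|H_{j+1}|)\les\cD$. Also
$\|e^{-s}G^2\|_{L^1}\les\dd\|e^{-s}G\|_{L^2}$. Apply Lemma \ref{linest} to $\chi_jy$ and sum
over $j$. The terms with a factor $\dd$, $1/L$ or $e^{-mL}$ can be absorbed, leaving
\begin{equation}\label{half}
 \|e^{-s}G\|_{L^2}\les\Theta+\cD .
\end{equation}

Now let $j\ge2$. Take a cutoff $0\le\chi\le1$ supported in $[S^-,S^+]$, equal to $1$ on
$[S^-+1,S^+-1]$, with bounded derivative. By \eqref{LZ},
$-\int\chi_sW=\int\chi h([\cT]+O(\Xi^2))$. Since $\|he^s\|_{L^2\cap L^\infty}\les\la_j$, we
have $\int h|\cT|\les\la_j\Theta$ and $\int hG^2\les\la_j\dd\|e^{-s}G\|_{L^2}$. With $K$ a
large fixed constant, Lemma \ref{wron} gives
\[
 |H_j|\les|H_{j+1}|+\la_j\Theta+\la_j\dd\,(\Theta+\cD).
\]
Divide by $\la_j$, use $|H_{j+1}|/\la_j\le\dd\,\cD$, and sum. This gives $\cD\les\Theta$, and
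\eqref{half} finishes the proof.
\end{proof}

%------------------------------------------------------------
\section{The Flow Near a Bubble Tower}

To handle a hypothetical singularity we shall cut off the solution, so we consider smooth
curves $v(t)$ of smooth profiles which may solve \eqref{eq} only on a half-line. From now on
\[
 \Theta(t):=\|e^{-s}\cT(v)\|_{L^2}+\|e^sv_t\|_{L^2}.
\]
For solutions this changes $\Theta$ by a constant factor. Near a tower, \eqref{crude} and
Proposition \ref{coer} give
\begin{equation}\label{basic}
 \|e^{-s}G\|_{L^2}+\sum_j\frac{|H_j|}{\la_j}+\sum_j\la_j|\dot w_j|\les\Theta .
\end{equation}

\subsection{Trapping}

\begin{lemma}\label{trap}
For every $\eta>0$ there is $\delta>0$ with the following property. If, on a time interval
starting at $t_0$,
\[
 d_N(v(t_0))\le\delta,\qquad E(v(t))\le2mN+\delta,\qquad \int\Theta^2dt\le\delta,
\]
then $d_N(v(t))\le\eta$ on the whole interval.
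\end{lemma}

\begin{proof}
We may assume $\eta$ is small. As long as $d_N(v)\le\eta$, \eqref{basic} gives
\[
 \Big|\frac d{dt}|H_j|\Big|\les\frac{|H_j|}{\la_j}\,\Theta\les\Theta^2,
\]
so $|H_j|\les\delta$. The gaps between the $\si_j$ thus have length at least $L$, where
$L\to\infty$ as $\delta\to0$. Since $\int|V|^2\les1$, the middle third of each gap contains a
point where $|V|^2\les1/L$. As $\|g\|_{L^\infty}\les\eta$, the value of $v$ there is near the
same pole as that of $U$. Adding two points near $\pm\infty$, we see that $v(t)$ is
$(N,\delta')$-ordered with $\delta'\to0$ as $\delta\to0$. By Lemma \ref{ordered},
$d_N(v(t))\le\eta/2$ if $\delta$ is small. The claim follows by continuity.
\end{proof}

\subsection{Reduction to a tower}

For a maximal solution on $[0,T)$, let $R(t)=\sqrt{T-t}$ if $T<\infty$, and $R(t)=\sqrt t$ if
$T=\infty$.

\begin{proposition}\label{reduce}
Let $v$ be a maximal solution with $v(+\infty)=\kk$. Either $T=\infty$ and $v(t)\to\kk$ in
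$H^1$, or there is $N\ge1$ with the following property. For every $\delta>0$ there are
$t_*<T$ and a curve $\tilde v$ on $[t_*,T)$ for which
\begin{equation}\label{trapped}
 \dd(t)\le\delta,\qquad \la_1(t)\le\delta R(t),\qquad \int_{t_*}^T\Theta^2dt\le\delta .
\end{equation}
If $T=\infty$, then $\tilde v=v$. If $T<\infty$, then $\tilde v$ agrees for $s\le\log R(t)$
with $v$ or with $(\bar V,-v_3)$.
\end{proposition}

\begin{proof}
Let $\chi_S=\chi(\cdot-S)$, where $\chi$ is nonincreasing, $\chi=1$ on $(-\infty,0]$ and
$\chi=0$ on $[1,\infty)$. By \eqref{local},
\begin{equation}\label{flux}
 \Big|\frac d{dt}\int\en\chi_S\Big|\les\Theta^2+e^{-S}\Theta,\qquad
 \frac d{dt}\int\en(1-\chi_S)\les e^{-S}\Theta .
\end{equation}
Since $\Theta\in L^2(0,T)$, there are times $t_n\to T$ with $R(t_n)\Theta(t_n)\to0$.

\emph{The case $T=\infty$.} Integrate the second inequality from $t_0$ to $t$ with
$e^S=c\sqrt t$, and let first $t$ and then $t_0$ tend to infinity. For each $c>0$, the energy
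in $r\ge c\sqrt t$ tends to zero. Apply Lemma \ref{seq} to $v(t_n,\cdot+\log R(t_n))$. We
obtain $E(v(t))\to2mN$, and $v(t_n)$ is $(N,o(1))$-ordered. If $N=0$, then $v(t)\to\kk$.
Otherwise Lemmas \ref{ordered} and \ref{trap} give $d_N(v(t))\to0$. Also $\la_1=o(\sqrt t)$,
because the interval $|s-\si_1|\le1$ carries a fixed amount of energy.

\emph{The case $T<\infty$.} On a bounded interval $I$, the formula for $\cT$ gives
$\|v_{ss}\|_{L^1(I)}\les_I1+\Theta$. Consequently
\begin{equation}\label{H2}
 \|v_s\|_{L^\infty(I)}+\big\||v_s|^2\big\|_{L^2(I)}+\|v_{ss}\|_{L^2(I)}\les_I1+\Theta .
\end{equation}
Together with $v_t\in L^2((0,T)\times I)$, this shows that $v(t)$ converges in $H^1(I)$ as
$t\to T$. By \eqref{flux}, the energy near $s=+\infty$ is uniformly small, and
$E_S=\lim_{t\to T}\int\en\chi_S$ exists. Let $E_*=\lim_{S\to-\infty}E_S$. If $E_*=0$, then
$v(t)$ converges in $v_0+H^1$, contrary to Proposition \ref{lwp}. So $E_*>0$.

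Integrating \eqref{flux} over $[t,T)$ with $e^S$ a fixed multiple of $R(t)$ shows that
\begin{equation}\label{selfsim}
 E\big(v(t);(-\infty,\log(cR(t))]\big)\to E_*\qquad\text{for every }c>0 .
\end{equation}
Lemma \ref{seq} applies as before and gives $E_*=2mN$ with $N\ge1$.

Given a small $\delta'>0$, fix $S$ with $E_{S+1}\le E_*+\delta'$. For each $c>0$ and $t$ near
$T$, the energy on $[\log(cR(t)),S+1]$ is at most $2\delta'$. So $v$ is within
$O(\sqrt{\delta'})$ of one fixed pole there, and by symmetry we may assume this pole is $\kk$.
Let $\tilde v$ be the normalization of $\kk+\chi_S(v-\kk)$. Then
$E(\tilde v)\le2mN+O(\delta')$, and by \eqref{H2} the function $\Theta$ of $\tilde v$ is
square integrable up to $T$. For large $n$, $\tilde v(t_n)$ is
$(N,O(\sqrt{\delta'}))$-ordered. If $\delta'$ is small, Lemmas \ref{ordered} and \ref{trap}
give the first and third parts of \eqref{trapped}. The second follows, for $t$ near $T$,
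because $\tilde v$ has energy $O(\delta')$ in $r\ge cR(t)$.
\end{proof}

We write $v$ in place of $\tilde v$ from now on.

\subsection{Modulation argument}

Let $\la_0(t)=e^{\si_0(t)}$ be an auxiliary scale, equal either to $R(t)$ or to a constant,
so that $|\dot\si_0|\le\la_0^{-2}$. No bubble is attached to it: we keep $h_0=H_1=0$. We say
that condition $\mathrm A_j(\eta)$ holds if $v$ solves \eqref{eq} for $s\le\si_0$, and
\[
 \dd\le\eta,\qquad \la_1\le\eta\la_0,\qquad\text{and, if $m=2$,}\quad
 \int_{\si_j}^{\si_{j-1}}|g|\,ds\le\eta .
\]
Put $\Upsilon_1=\Theta^2+\Theta/\la_0$, and $\Upsilon_j=\Theta^2$ for $j\ge2$.

\begin{proposition}\label{mod}
For every $\ep\in(0,1)$ there are $\eta>0$ and $C_\ep$ with the following property. If
$\mathrm A_j(\eta)$ holds on a time interval, there is a $C^1$ function $\hat w_j$ with
$|\hat w_j-w_j|\le\ep$ and
\begin{equation}\label{law}
 \Big|\frac{d\hat w_j}{dt}-m\kappa\ga\,\frac{\bar H_j-H_{j+1}}{\la_j^2}\Big|
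 \le\ep\,\frac{|H_j|+|H_{j+1}|}{\la_j^2}+C_\ep\Upsilon_j .
\end{equation}
\end{proposition}

\begin{proof}
We choose $K$ large depending on $\ep$, and then $\eta$ small depending on $K$. Dependence of
constants on $K$ is shown explicitly. Drop the index $j$, and write
$\Delta=\la^{-2}(|H_j|+|H_{j+1}|)$. Take $S^\pm$ as in Lemma \ref{wron}, except that
$S^+=\si_0-K$ when $j=1$. Let $0\le\chi(s,t)\le1$ be supported in $[S^-,S^+]$ and equal to
$1$ on $[S^-+1,S^+-1]$, with fixed transition profiles that move with $S^\pm$.

\emph{Step 1: the correction.} Since $\int\operatorname{sech}^2(ms)e^{2s}ds=8/\kappa$, the
functions
\[
 \rho=\tfrac\kappa8\,h\,e^{2(s-\si)},\qquad P(s)=\int_s^\infty\rho h\,ds'
\]
satisfy $P(-\infty)=1$. Because $m\ge2$,
\begin{equation}\label{rho}
 \rho\les1,\qquad \la^{-2}h\les e^{-2s},\qquad (1-\hat h)\rho+P\rho\les h .
\end{equation}
Let $A=\int\chi\rho|Z|$. The weight $\rho$ is integrable on $(-\infty,\si]$, and on all of
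$\R$ if $m\ge3$. So $|Z|\les|g|+\tilde h$ and $\mathrm A_j(\eta)$ give
$A\les\eta+e^{-mK}$.

Define the real-linear map $\ell(z)=(1-\frac2m)\Re z-i\Im z$. At each time solve
\begin{equation}\label{Phi}
 \Phi_s=\chi\rho Z\,M,\qquad M:=e^{\ell(\Phi)},\qquad \Phi(-\infty,t)=0 .
\end{equation}
Since $A$ is small, the solution exists for all $s$, and
\[
 |\Phi|\le2A,\qquad |M-1|\les A,\qquad |M_s|\les\chi\rho|Z| .
\]
We set $\hat w(t)=w(t)+\Phi(+\infty,t)$.

\emph{Step 2: its time derivative.} By \eqref{eq} and \eqref{LZ},
$[v_t]=e^{-2s}(\ga\cL Z+O(\Xi^2+|\cT|^2))$ on the support of $\chi$. Also
$\rho_t=\dot\si(m\hat h-2)\rho$. Combining these with \eqref{Zt} and \eqref{rho},
\begin{equation}\label{rZ}
 (\rho Z)_t=\tfrac\kappa8\ga\la^{-2}W_s-\dot w\rho h+\ell(\dot w)\rho Z
 +O\big(\la^{-2}h(\Xi^2+|\cT|^2)+|\dot w|h\Xi\big).
\end{equation}
The term $\ell(\dot w)\rho Z$ is the troublesome one, and the factor $M$ was chosen to deal
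with it. Indeed, for $Y=\dot w+\Phi_t$, differentiating \eqref{Phi} in time turns it into
$\ell(Y)\rho Z$:
\[
 Y_s=M\Big(\chi\big(\tfrac\kappa8\ga\la^{-2}W_s-\dot w\rho h\big)+\chi_t\rho Z
 +\chi\rho Z\,\ell(Y)\Big)+O\big(\chi\la^{-2}h(\Xi^2+|\cT|^2)+\chi|\dot w|h\Xi\big).
\]
Put
\[
 \tilde Y=Y-M\big(\tfrac\kappa8\ga\la^{-2}\chi W+\dot wP\big).
\]
Then $\tilde Y(-\infty)=0$ and $\tilde Y(+\infty)=d\hat w/dt$. By \eqref{rho} and
$|W|\les h\Xi$, the product of $\chi\rho|Z|$ with $|Y-\tilde Y|$ is bounded by the error
term above. Therefore
\[
 \tilde Y_s=M\cS+O(\chi\rho|Z||\tilde Y|)+O(\cR),
\]
where
\[
 \cS=-\tfrac\kappa8\ga\la^{-2}\chi_sW+\chi_t\rho Z,\qquad
 \cR=\chi\la^{-2}h(\Xi^2+|\cT|^2)+\chi|\dot w|h\Xi+(1-\chi)|\dot w|\rho h .
\]
Gronwall's inequality in $s$ gives
\begin{equation}\label{exact}
 \frac{d\hat w}{dt}=\int\cS+O\Big(A\int|\cS|+\int\cR\Big).
\end{equation}

\emph{Step 3: the errors.} By \eqref{LZ}, \eqref{basic}, \eqref{rho} and Lemma \ref{wron},
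the first term of $\cR$ has integral $\les\Theta^2+e^{-mK}\Delta$. The same holds for the
second term, by Cauchy--Schwarz and $|\dot w|\les\Theta/\la$. For the third, $\rho h$ decays
at rate $2m-2\ge m$ to the right of $\si$ and at rate $2m+2$ to the left. Its integral is
therefore at most $C_K\Theta\la^{-1}(|H_j|+|H_{j+1}|)\le C_K\Theta^2$, with an additional
term $C_K\Theta\la/\la_0^2$ when $j=1$. Thus
\begin{equation}\label{Rest}
 \int\cR\les e^{-mK}\Delta+C_K\Theta^2+\mathbf 1_{j=1}C_K\Theta\la/\la_0^2 .
\end{equation}

It remains to evaluate $\cS$, which lives on the transition intervals. At $S^-$, and at $S^+$
when $j\ge2$, Lemma \ref{wron} shows that the first term of $\cS$ contributes in total
$m\kappa\ga\la^{-2}(\bar H_j-H_{j+1})+O(e^{-mK}\Delta)$, and has $L^1$ norm $O(\Delta)$. For
the second term we use $|Z|\le1$ and \eqref{basic}. At $S^-$ its integral is at most
$C_K\mu_{j+1}^{m+2}\Theta/\la_{j+1}\le C_K\Theta^2$. At $S^+$, for $j\ge2$, it is at most
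\[
 C_K\,\mu_j^{m-2}\frac{\Theta}{\la_{j-1}}=C_K\,\mu_j^{m-1}\frac\Theta{\la}
 \le C_K\Theta^2+e^{-mK}\Delta,
\]
since $2m-2\ge m$. Finally, if $j=1$, then near $S^+$ we have $|\cS|\le C_K\la_0^{-2}\Xi$,
and $\int_{S^+-1}^{S^+}\Xi\les\la_0\Theta$ by \eqref{basic}. This contributes at most
$C_K\Theta/\la_0$. Inserting these bounds in \eqref{exact} proves \eqref{law}.
\end{proof}

\subsection{The necks when \texorpdfstring{$m=2$}{m=2}}

For $m=2$, condition $\mathrm A_j$ includes an $L^1$ bound which does not follow from
smallness in $H^1$. We obtain it from a weighted energy estimate. Note that in this case
\begin{equation}\label{m2}
 \frac{|H_j|}{\la_j^2}=\frac1{\la_{j-1}^2}\quad(j\ge2),\qquad
 \frac{|H_{j+1}|}{\la_j^2}=\Big(\frac{|H_{j+1}|}{\la_{j+1}}\Big)^2\les\Theta^2\quad(j<N).
\end{equation}

\begin{lemma}\label{neck}
Let $m\ge2$, $\la_0=R$ and $\eta>0$. If $\delta$ in Proposition \ref{reduce} is small enough,
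then $\mathrm A_j(\eta)$ holds for every $j$ and all $t$ sufficiently close to $T$.
\end{lemma}

\begin{proof}
Only the case $m=2$ needs proof. We may assume that $\eta$ is admissible in Proposition
\ref{mod} for $\ep=1/10$. Fix $j$ and a time $t_1$ near $T$. Let $\Lambda=\la_{j-1}(t_1)$ and
$J=[t_1-c\Lambda^2,t_1]$, where $c<1/2$ is a small constant, to be fixed before $\delta$.
Since $\Lambda\le R(t_1)$, we have $J\subset[t_*,T)$. On $J$ we have
$\Lambda/2\le\la_{j-1}\le2\Lambda$; for $j\ge2$ this follows from
$|\dot\la_{j-1}|\les\Theta$. Choose $t_0\in J$ with $\Lambda^2\Theta(t_0)^2\le\delta/c\le1$.
Let $[t_0,t_2]\subset J$ be the maximal interval on which $|\si_j-\si_j(t_0)|\le1$. We work
on this interval.

Let $S_-=\si_j(t_0)+3$, $S_+=\log\Lambda-3$, and $p=v_s-2\iota_j(\kk-v_3v)$. Since $p$
vanishes for $v=Q_j$, we have $|p|\les G+\tilde h_j$ on $I_j$. By \eqref{basic},
\begin{equation}\label{pw}
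 \int_{S_-}^{S_+}e^{-2s}|p|^2\les\Theta^2+\Lambda^{-2}.
\end{equation}
On $[S_-,S_+]$ we have $\iota_jv_3\ge3/4$. By \eqref{bog} and the definition of $p$,
\begin{equation}\label{ode}
 \p_s|p|\ge\tfrac32|p|-|\cT|,\qquad \p_s|V|\le|p|-\tfrac32|V| .
\end{equation}

Take the time-independent weight
\[
 \omega=\chi^2\exp\big(\beta\min(s-S_-,S_+-s)\big),
\]
where $0<\beta<1/2$ and $\chi$ is a cutoff to $[S_-,S_+]$ with transitions of unit length.
Then $|\omega_s|\le\beta\omega$ away from the transitions, and $|\omega_s|\les\sqrt\omega$ on
them. Integrate $\p_s(e^{-2s}|p|^2\omega)$ and use \eqref{ode} and \eqref{pw}. This gives the
Hardy inequality
\[
 \int e^{-2s}|p|^2\omega\les\int e^{-2s}|\cT|^2\omega+\Theta^2+\Lambda^{-2},
\]
uniformly in $\beta$. On the other hand, \eqref{local} and \eqref{pw} give
\[
 \frac d{dt}\int\tfrac12|p|^2\omega\le-\frac a2\int e^{-2s}|\cT|^2\omega
 +C\beta^2\int e^{-2s}|p|^2\omega+C(\Theta^2+\Lambda^{-2}).
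\]
Fixing $\beta$ small, we get $\frac d{dt}\int|p|^2\omega\les\Theta^2+\Lambda^{-2}$. At time
$t_0$ we have $\int|p|^2\omega\les1$, by \eqref{pw} and $\omega e^{2s}\les\Lambda^2$. Hence
$\int|p|^2\omega\les1$ on $[t_0,t_2]$.

For $L\ge1$ let $I=[S_-+L,S_+-L]$, which may be empty. By Cauchy--Schwarz,
$\int_I|p|\les e^{-\beta L/2}$. The second inequality in \eqref{ode} then gives
$\int_I|V|\les\delta+e^{-\beta L/2}$. On $I$ we have $|g|\les|V|+\sum h_i$, and the rest of
$[\si_j,\si_{j-1}]$ has length $O(L)$. So
\[
 \int_{\si_j}^{\si_{j-1}}|g|\les L\delta+e^{-\beta L/2}.
\]
Choosing first $L$ and then $\delta$, we obtain $\mathrm A_j(\eta)$ on $[t_0,t_2]$.
Proposition \ref{mod} and \eqref{m2} now yield
\[
 |w_j(t)-w_j(t_0)|\le\tfrac15+C(c+\sqrt\delta)\le1\qquad\text{on }[t_0,t_2],
\]
if $c$ and $\delta$ are small. Thus $|\si_j-\si_j(t_0)|\le1/2$ there, and so $t_2=t_1$.
\end{proof}

\subsection{Monotonicity of the interactions}

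We now show that the bubbles inside a given one have almost no cumulative effect on it.

\begin{proposition}\label{mono}
For every $\ep>0$ there are $\eta>0$ and $C_\ep$ with the following property. If
$\mathrm A_j(\eta)$ holds on $[t_1,t_2]$ for all $j\ge l$, then
\[
 \Big|w_l(t_2)-w_l(t_1)-m\kappa\ga\int_{t_1}^{t_2}\frac{\bar H_l}{\la_l^2}\,dt\Big|
 \le\ep\Big(1+\int_{t_1}^{t_2}\frac{|H_l|}{\la_l^2}\,dt\Big)+C_\ep\int_{t_1}^{t_2}\Upsilon_l\,dt .
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{mod} with $\ep$ small. For $j>l$ define
\[
 \psi_j=\Im(\hat w_j+\hat w_{j-1})-\arg\ga,\qquad
 F_j=\exp\Big(\frac2m\Re(\hat w_j-\hat w_l)\Big)\cos\psi_j .
\]
Here $\psi_j=\vartheta_j-\arg\ga+O(\ep)$, and the exponential is comparable to
$(\la_j/\la_l)^2\le\eta^2$. By \eqref{law},
\[
 \frac{d\hat w_j}{dt}=m\kappa|\ga|\frac{|H_j|}{\la_j^2}\big(e^{-i\psi_j}+O(\ep)\big)
 +O\Big(\frac{|H_{j+1}|}{\la_j^2}+C_\ep\Theta^2\Big).
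\]
In $dF_j/dt$, the leading term $e^{-i\psi_j}$ produces the factor
$\frac2m\cos^2\psi_j+\sin^2\psi_j\ge\frac2m$, which is positive whatever the phase. The
derivatives of $\hat w_{j-1}$ and $\hat w_l$ are bounded using \eqref{law}, and gain a factor
$\eta^2$ from the separation of scales. Hence, for some $c>0$,
\[
 \frac{dF_j}{dt}\ge\frac1{\la_l^2}\Big(c|H_j|-C|H_{j+1}|-C\eta^2\sum_{i\ge l}|H_i|\Big)
 -C_\ep\Upsilon_l .
\]
Let $F=\sum_{j>l}B^jF_j$ with $B=2+2C/c$. For small $\eta$ we have $|F|\les\eta^2$ and
\[
 \frac{dF}{dt}\ge\frac c4\sum_{j>l}\frac{|H_j|}{\la_l^2}-C'\eta^2\frac{|H_l|}{\la_l^2}
 -C'_\ep\Upsilon_l .
\]
Integrating in time,
\[
 \int_{t_1}^{t_2}\frac{|H_{l+1}|}{\la_l^2}\les\eta^2\Big(1+\int_{t_1}^{t_2}\frac{|H_l|}{\la_l^2}\Big)
 +C'_\ep\int_{t_1}^{t_2}\Upsilon_l .
\]
Insert this in the time integral of \eqref{law} for $j=l$, and rename $\ep$.
\end{proof}

%------------------------------------------------------------
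\section{Completion of the Proofs}

\subsection{Global regularity}

\begin{proof}[Proof of Theorem \ref{global}]
Suppose the second alternative of Proposition \ref{reduce} holds, with $T$ finite or
infinite. By Lemma \ref{neck}, we may apply Proposition \ref{mono} with $l=1$, $\ep=1$ and
$\la_0=R$ on some interval $[t_1,T)$. Since $H_1=0$, Cauchy--Schwarz gives
\begin{equation}\label{sqrtlog}
 |\si_1(t)-\si_1(t_1)|\les1+\int_{t_1}^t\Big(\Theta^2+\frac\Theta R\Big)dt'
 \les1+\Big|\log\frac{R(t)}{R(t_1)}\Big|^{1/2}.
\end{equation}
If $T<\infty$, this contradicts $\si_1(t)\le\log R(t)\to-\infty$. Hence $T=\infty$.
\end{proof}

We turn to Theorem \ref{asym}. The convergence to a tower is now contained in Proposition
\ref{reduce}. Assume $N\ge1$. By Lemma \ref{neck}, for every $\eta$ the conditions
$\mathrm A_j(\eta)$ hold with $\la_0=\sqrt t$ at all large times. By \eqref{sqrtlog},
$\la_1=t^{o(1)}$.

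\subsection{The largest bubble}

Let $m\ge3$. For large $t_1$, Proposition \ref{mono} applies on $[t_1,t_2]$ with any
sufficiently large constant $\la_0$. Letting $\la_0\to\infty$,
\[
 |w_1(t_2)-w_1(t_1)|\le\ep+C_\ep\int_{t_1}^\infty\Theta^2dt .
\]
So $w_1$ converges, which is the first part of (2).

Now let $m=2$. We prove \eqref{tail}. Take $j=1$, $\la_0=\sqrt t$ and a fixed $\ep$ in the
proof of Proposition \ref{mod}; constants may now depend on $K$. Let $S(t)=\frac12\log t-K$.
Let $\phi(s,t)$ be the outer factor of $\chi$, so that $\phi=1$ for $s\le S-1$ and $\phi=0$
for $s\ge S$. We write $\approx$ for equality up to a function in $L^1(dt)$ on $[t_*,\infty)$,
where $t_*$ is large.

\emph{Step 1: reduction to the outer boundary.} We have $A\les\int_{s\le S}\rho|g|+|H_2|$.
By Lemma \ref{neck} and \eqref{basic}, it follows that
\begin{equation}\label{Asmall}
 |\hat w_1-w_1|\le2A,\qquad A\to0,\qquad A\les\sqrt t\,\Theta .
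\end{equation}
By \eqref{m2} and \eqref{Rest}, $\int\cR$ and the inner part of $\int|\cS|$ are
$O(\Theta^2+\la_1^2/t^2)$, which is integrable in time. The outer part of $\int|\cS|$ is
$O(\Theta/\sqrt t)$, so $A\int|\cS|\approx0$ as well.

On $[S-1,S]$ we have $h_1\les\la_1^2/t$, and
\[
 Z=e^{-i\al_1}V+O(h_1),\qquad \rho=\tfrac4\pi+O(h_1),\qquad
 \la_1^{-2}W=2e^{-2s}\big(e^{-i\al_1}(V_s+2V)+O(h_1(1+|v_s|))\big).
\]
So \eqref{exact} becomes
\begin{equation}\label{wf}
 \frac{d\hat w_1}{dt}\approx e^{-i\al_1}f,\qquad
 f(t):=\frac4\pi\int\big(\phi_tV-\ga e^{-2s}\phi_s(V_s+2V)\big)\,ds .
\end{equation}
Here $|f|\les\Theta/\sqrt t+\la_1^2/t^2$. Thus $tf$ and $A$ both belong to $L^2(dt/t)$, and
$e^{-i\al_1}$ may be replaced in \eqref{wf} by $e^{-i\Im\hat w_1}$.

\emph{Step 2: comparison with the initial data.} Let $\Gamma=|v-\kk|+|v_s|$. By \eqref{eq},
\[
 V_t=\ga\,\p_s\big(e^{-2s}(V_s+2V)\big)+\cN,\qquad |\cN|\les e^{-2s}(\Gamma^2+|\cT|^2).
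\]
Let $\Omega=\{(s,t):t\ge0,\ s\ge S(\max(t,t_*))-1\}$. For $t\ge t_*$ we have
$\Gamma\les G+h_1$ on $\Omega$. So \eqref{basic} and $\la_1=t^{o(1)}$ give
\begin{equation}\label{Omega}
 \iint_\Omega e^{-2s}(\Gamma^2+|\cT|^2)\,ds\,dt<\infty .
\end{equation}
Define $B=B_1+B_2$, where
\begin{align*}
 B_1(t)&=-\frac{4\ga}\pi\int_0^t\!\!\int e^{-2s}\phi_s(s,t)\,(V_s+2V)(t',s)\,ds\,dt',\\
 B_2(t)&=\frac4\pi\int\big(\phi(s,t)-\mathbf 1_{s\le\frac12\log t}\big)V_0(s)\,ds .
\end{align*}
By Cauchy--Schwarz,
\[
 |B_1(t)|^2\les\int_0^t\!\!\int_{S(t)-1}^{S(t)}e^{-2s}\Gamma^2\,ds\,dt' .
\]
By \eqref{Omega} and $V_0\in L^2$, we conclude that $B\in L^2(dt/t)$ and $B\to0$.
Differentiating $B_1$, integrating by parts in $s$, and using the equation for $V$, we find
\[
 \dot B_1=f-\frac4\pi\int\phi_tV_0\,ds-\frac4\pi\int_0^t\!\!\int\phi_t(s,t)\,\cN(t',s)\,ds\,dt' .
\]
The last term is integrable in time, by \eqref{Omega} and $\int|\phi_t|\,dt\les1$. Adding
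$\dot B_2$,
\[
 f\approx\dot B+\frac2{\pi t}V_0(\tfrac12\log t).
\]

\emph{Step 3: conclusion.} By \eqref{wf}, and since $tf,B\in L^2(dt/t)$ with $B$ bounded, we
have $B\,d\hat w_1/dt\approx0$. Therefore
\[
 \frac d{dt}\big(\hat w_1-e^{-i\Im\hat w_1}B\big)
 \approx\frac2{\pi t}e^{-i\Im\hat w_1}V_0(\tfrac12\log t)
 \approx\frac2{\pi t}e^{-i\al_1}V_0(\tfrac12\log t).
\]
The last step uses \eqref{Asmall} and $V_0\in L^2$. Since $B\to0$ and $\hat w_1-w_1\to0$,
the quantity \eqref{tail} converges.

\subsection{The inner bubbles}

We argue by induction on $l\ge2$. When $m\ge3$, the induction hypothesis includes the
convergence of $\al_{l-1}$. Introduce a new time variable and an angle,
\[
 x=m\kappa|\ga|\int_{t_*}^t\frac{|H_l|}{\la_l^2}\,dt',\qquad \psi=\vartheta_l-\arg\ga .
\]
Proposition \ref{mono} says that
\begin{equation}\label{pseudo}
 w_l(x_2)-w_l(x_1)=\int_{x_1}^{x_2}e^{-i\psi}dx+o(1)(1+x_2-x_1).
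\end{equation}
Here and below, $o(1)\to0$ as the earlier time tends to infinity, uniformly in the later one.

First, $x\to\infty$ as $t\to\infty$. For $m\ge3$, $w_l$ would otherwise converge, whereas
$\la_l\le\mu_l\la_1\to0$. For $m=2$ it follows from \eqref{m2} and $\la_{l-1}^2\le t$.
Next, when $m=2$, \eqref{basic} and \eqref{m2} give
\begin{equation}\label{slow}
 |w_{l-1}(x_2)-w_{l-1}(x_1)|\les\int\frac\Theta{\la_{l-1}}\,dt=o(1)(x_2-x_1)^{1/2}.
\end{equation}
When $m\ge3$, $\Im w_{l-1}$ converges. In both cases, since
$\vartheta_l=\Im(w_l+w_{l-1})$,
\[
 \psi(x_2)-\psi(x_1)=-\int_{x_1}^{x_2}\sin\psi\,dx+o(1)(1+x_2-x_1).
\]
By Gronwall's inequality, on intervals of any fixed length $\psi$ is $o(1)$-close to the
solution of $\psi'=-\sin\psi$ with the same initial value.

We claim that $\psi\to\pi$ modulo $2\pi$. If not, there are $d\in(0,1)$ and $x_n\to\infty$
with $\operatorname{dist}(\psi(x_n),\pi+2\pi\mathbb Z)\ge d$. The flow of $\psi'=-\sin\psi$
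decreases the distance to $2\pi\mathbb Z$. In a fixed time $X$ it brings every point at
distance at least $d$ from $\pi+2\pi\mathbb Z$ to within $1/4$ of $2\pi\mathbb Z$. Iterating
over intervals of length $X$, we find that $\operatorname{dist}(\psi,2\pi\mathbb Z)\le1$ for
all large $x$. The real part of \eqref{pseudo} then gives $m\si_l\ge x/3-C$. For $m\ge3$ this
contradicts the boundedness of $\la_1$. For $m=2$, \eqref{slow} gives $\si_{l-1}=o(x)$, which
contradicts $\mu_l\to0$. This proves the claim, and hence (1). For $m\ge3$ it also shows that
$\al_l$ converges.

The real part of \eqref{pseudo} now reads
\begin{equation}\label{rate}
 m\big(\si_l(x_2)-\si_l(x_1)\big)=-(x_2-x_1)+o(1)(1+x_2-x_1).
\end{equation}
For $m=2$ we have $\kappa=16/\pi$, and \eqref{rate} with \eqref{m2} is the last formula
in (3). For $m\ge3$, \eqref{rate} and dominated convergence give
\[
 m\kappa|\ga|\int_{t_*}^t\la_{l-1}^{-m}\,dt'=\int_0^x\la_l^{2-m}\,dx'
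 =\Big(\frac m{m-2}+o(1)\Big)\la_l(t)^{2-m}.
\]
Insert $\la_{l-1}=(c_{l-1}+o(1))t^{-\beta_{l-1}}$, with $\beta_1=0$, and use
$(m-2)\beta_l=1+m\beta_{l-1}$. This gives (2) and completes the proof of Theorem
\ref{asym}. \qed

\subsection{Existence of towers}

\begin{proof}[Proof of Theorem \ref{exist}]
For $N=1$, take a harmonic map. Let $N\ge2$, and fix a small $\eta$. Let $\delta_1$ be small
compared with $\delta$, with $m$, and with the constant that Lemma \ref{trap} assigns to
$\eta$.

For $\mathbf y=(y_2,\dots,y_N)$ in the torus $\mathbb T^{N-1}$, let $U$ be the tower with
$\si_j=-jL$, $\al_1=0$ and $\vartheta_j=y_j$. Let $v^{\mathbf y}$ be the solution with initial
data $U/|U|$. For large $L$, all these data satisfy $|E-2mN|<\delta_1$ and
$d_N\le\delta_1$. It suffices to find $\mathbf y$ with $E(v^{\mathbf y}(t))>2mN-\delta_1$ for
all $t$. Indeed, by Theorem \ref{asym} the limiting energy is a multiple of $2m$, so it must
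then equal $2mN$.

Suppose there is no such $\mathbf y$, and let $t(\mathbf y)$ be the first time at which the
energy equals $2mN-\delta_1$. By \eqref{diss} and Lemma \ref{trap}, $d_N\le\eta$ up to that
time. By Proposition \ref{coer}, $\Theta\gtrsim|H_2|/\la_2>0$ there, so the energy is strictly
decreasing. Hence $t(\mathbf y)$ is continuous.

Consider the profiles $v=v^{\mathbf y}(t(\mathbf y))$. Their relative phases are continuous
maps $\vartheta_j:\mathbb T^{N-1}\to\R/2\pi\mathbb Z$. The flow shows that these are homotopic
to the coordinate maps $y_j$. So the cup product of their classes in
$H^1(\mathbb T^{N-1};\mathbb Z)$ is nonzero.

Let $O_j$ be the open set of those $\mathbf y$ for which $V$ has no zero in
$[\si_j,\si_{j-1}]$. On $O_j$, the total change of $\arg V$ along this interval is a
continuous real function. Since $V(\si_i)=e^{i\al_i}+O(\eta)$, it equals $\pm\vartheta_j$
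modulo $2\pi$, up to $O(\eta)$. So the class of $\vartheta_j$ vanishes on $O_j$. If the sets
$O_2,\dots,O_N$ covered the torus, the cup product would vanish.

Hence, for some $\mathbf y$, $V$ has a zero in every interval $[\si_j,\si_{j-1}]$. At such a
point $v=\iota_j\kk$, because $v$ is uniformly close to $U$. Thus $v$ passes from pole to pole
$N$ times, and \eqref{bog} gives $E(v)\ge2mN$. This contradicts $E(v)=2mN-\delta_1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BPT} I. Bejenaru, M. Pillai, D. Tataru, \emph{Near soliton evolution for
2-equivariant Schr\"odinger maps in two space dimensions}, arXiv:2408.16973.

\bibitem{CDY} K.-C. Chang, W.-Y. Ding, R. Ye, \emph{Finite-time blow-up of the heat flow of
harmonic maps from surfaces}, J. Differential Geom. 36 (1992), 507--515.

\bibitem{CH} P.-H. Chung, D. Han, \emph{Continuation and threshold global strong solutions
for the two-dimensional Landau--Lifshitz--Gilbert equation}, arXiv:2610.02714.

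\bibitem{GH} B. Guo, M.-C. Hong, \emph{The Landau--Lifshitz equation of the ferromagnetic
spin chain and harmonic maps}, Calc. Var. Partial Differential Equations 1 (1993), 311--334.

\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, \emph{Asymptotic stability,
concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and
Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010), 205--242.

\bibitem{GR} S. Gustafson, D. Roxanas, \emph{Global solutions for the critical,
higher-degree corotational harmonic map heat flow to $\Sp$}, arXiv preprint, November 2017.

\bibitem{Ha} P. Harpes, \emph{Uniqueness and bubbling of the 2-dimensional Landau--Lifshitz
flow}, Calc. Var. Partial Differential Equations 20 (2004), 213--229.

\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Bubble decomposition for the harmonic map heat flow
in the equivariant case}, Calc. Var. Partial Differential Equations 62 (2023);
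arXiv:2210.14963.

\bibitem{JLS} J. Jendrej, A. Lawrie, W. Schlag, \emph{Continuous in time bubble decomposition
for the harmonic map heat flow}, Forum Math. Pi (2025).

\bibitem{JK} U. Jeong, T. Kim, \emph{Classification for the 2-equivariant harmonic map heat
flow and the radial energy-critical nonlinear heat equation in dimension 6},
arXiv:2609.27683.

\bibitem{KM} K. Kim, F. Merle, \emph{On classification of global dynamics for energy-critical
equivariant harmonic map heat flows and radial nonlinear heat equation}, Comm. Pure Appl.
Math. (2025); arXiv:2404.04247.

\bibitem{LZ} Z. Li, L. Zhao, \emph{Asymptotic behaviors of Landau--Lifshitz flows from $\R^2$
to K\"ahler manifolds}, Calc. Var. Partial Differential Equations 56 (2017);
arXiv:1605.01245.

\bibitem{Q} J. Qing, \emph{On singularities of the heat flow for harmonic maps from surfaces
into spheres}, Comm. Anal. Geom. 3 (1995), 297--315.

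\bibitem{RS} P. Rapha\"el, R. Schweyer, \emph{Stable blowup dynamics for the 1-corotational
energy critical harmonic heat flow}, Comm. Pure Appl. Math. 66 (2013), 414--480.

\bibitem{Sa} D. Samuelian, \emph{Nonexistence of finite-time blow-up for the equivariant
harmonic map heat flow from $B^2$ to $S^2$}, arXiv:2606.24555.

\bibitem{St} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces},
Comment. Math. Helv. 60 (1985), 558--581.

\bibitem{To} P. Topping, \emph{Repulsion and quantization in almost-harmonic maps, and
asymptotics of the harmonic map flow}, Ann. of Math. 159 (2004), 465--534.

\bibitem{XZ} J. Xu, L. Zhao, \emph{Blowup dynamics for smooth equivariant solutions to energy
critical Landau--Lifschitz flow}, arXiv:2012.13879.

\bibitem{Y} Y. Yin, \emph{Construction of infinite time bubble tower solutions for energy
critical equivariant Schr\"odinger maps}, arXiv:2610.05075.

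\end{thebibliography}

\end{document}
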